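# The satisfiability transition of random $k$-SAT has a Gaussian scaling window

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k\ge3$, we prove that the number of clauses at which a random $k$-SAT formula becomes unsatisfiable is asymptotically normal, with variance $(s_k^2+o(1))n$ for a constant $s_k>0$. This determines the finite-size scaling function of the transition. We also prove that the backbone density of the last satisfiable formula has a limit law with no atom at zero.

## 1. Introduction

Szczegot [18], extending [2, 6], proved finite-size scaling laws for transitions that an algorithm can follow step by step, such as the emergence of a hypergraph core. The leading term is a Gaussian distribution function. When there are several critical times it is a multivariate one, and the transition point behaves like an extremum of several Gaussians. These proofs rest on differential equations for the algorithm. No such description is known for the satisfiability transition of random $k$-SAT, whose finite-size scaling has been studied since Kirkpatrick and Selman [12].

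Fix $k\ge3$. Draw independent uniform clauses, each on $k$ distinct variables out of $n$. Let $M_n$ be the first $m$ for which the first $m$ clauses are unsatisfiable.

**Previous results.**

- Friedgut [9] proved that the transition window has width $o(n)$. Wilson [20] proved that it has width $\Omega(\sqrt n)$.
- Ding, Sly and Sun [7] located the threshold for large $k$.
- Carenini [5] bounded the width by $O(n^{1/2+1/k})$. With the criterion of [1], this shows that $M_n/n$ converges to a constant $\alpha$ for every $k\ge3$.
- OpenAI [15] gave another proof of convergence and obtained $\operatorname{Var}M_n=\Theta(n)$. See also [10, 16], and [19] for the variance when $k=3$.

These results give the location and the order of the window. To my knowledge, neither its shape nor the existence of a limiting shape was known for any fixed $k\ge3$. For $k=2$ the window has the different order $n^{2/3}$ [4].

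**Theorem 1.** *For every $k\ge3$ there is $s_k\in(0,\infty)$ such that*
$$\frac{\operatorname{Var}M_n}{n}\to s_k^2,\qquad \frac{M_n-\mathbb EM_n}{\sqrt n}\Rightarrow N(0,s_k^2).$$
*Hence, with $\Phi$ the standard normal distribution function,*
$$\sup_m\left|\mathbb P(\text{the first $m$ clauses are satisfiable})-\Phi\Big(\frac{\mathbb EM_n-m}{s_k\sqrt n}\Big)\right|\to0 .$$

Formula (14) expresses $s_k^2$ as a sum over trees. The centering is at $\mathbb EM_n=\alpha n+o(n)$. We do not prove that it can be replaced by $\alpha n$.

Monasson et al. [14] predicted that the backbone appears discontinuously when $k\ge3$. The same proof gives the following form of that prediction.

**Theorem 2.** *Let $f_n$ be the fraction of variables that take the same value in all solutions of the first $M_n-1$ clauses. Then $f_n$ converges in distribution to a random variable $f$ with $\mathbb P(f\le\varepsilon)\le C_k\varepsilon^{k-1}$.*

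**Idea of the proof.** The *cost* of an extra constraint is the amount by which it advances unsatisfiability. If the transition point were the minimum of two Gaussians, the relative costs of constraints would depend on which one attained the minimum. We must exclude all behaviour of this kind.

A random formula contains a positive density of *switches*. These are variables whose value chooses between many constraints of one type and many of another, and an optimal assignment takes the cheaper side. Suppose that two formulas disagreed about relative costs. We could combine them by interpolation, reassemble the chosen sides into switches, and have constraints left over. The result would be a nearly satisfiable formula above the threshold, which is impossible. So relative costs are deterministic. This removes all nonlinear terms from the orthogonal expansion of the transition point.

**Credits and tools.** Deleting a variable and comparing short clauses with full ones is an idea from [9, 5, 15]. Allowing a budget of violations is related to the deletion argument in [15, 16]. The interpolation is that of [8, 3], and Salez [17] used it to obtain concavity in local data. The orthogonal expansion follows Janson [11].

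From this literature we use without proof only Wilson's lower bound. We also use the Efron–Stein and McDiarmid inequalities, and standard facts about a Poisson process with intensity $\mu$ [13]. With $D_x$ the change on adding a point $x$, these are:

- the Mecke formula;
- the Poincaré inequality $\operatorname{Var}F\le\int\mathbb E(D_xF)^2d\mu$;
- the derivative formula $\frac d{ds}\mathbb EF=\int \mathbb ED_xF\,d\dot\mu_s$;
- the chaos expansion.

Throughout, "w.h.p." means with probability tending to one.

## 2. Costs have bounded moments

Until the end of Section 7, a clause is an ordered tuple of literals. A random clause has independent uniform literals, so repeated variables are allowed.

The *clock* $\Pi$ is a rate-one Poisson process of random $k$-clauses. For an assignment $\sigma$, let $\tau(\sigma)$ be the minimum of $2^kn$ and the first time at which $\sigma$ violates a clause. For sets $S,A$ of assignments, put
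$$H(S)=\max_{\sigma\in S}\tau(\sigma),\qquad S_t=\{\sigma\in S:\tau(\sigma)>t\},\qquad c_S(A)=H(S)-H(S\cap A),$$
with $H(\emptyset)=0$. We write $H$ and $c(A)$ when $S$ is the whole cube. A union bound gives
$$\mathbb P(H\ge t)\le 2^ne^{-t/2^k}.\tag{1}$$
Costs satisfy
$$c_S(A\cap A')=c_S(A)+c_{S\cap A}(A'),\qquad c_S(A\cup A')=\min\{c_S(A),c_S(A')\},$$
$$c_S(A)=\int_0^{H(S)}\mathbf 1\{S_t\cap A=\emptyset\}\,dt.\tag{2}$$

**Tame relations.** Let $R$ be a nonempty Boolean relation of arity $|R|$. Call it *tame* if, for each coordinate $j$, it is implied by a conjunction of 2-clauses on disjoint pairs of coordinates other than $j$. Inside a cost, $R$ denotes the constraint obtained by applying $R$ to fresh independent uniform literals. We write $K$ for the $k$-clause relation.

Consider a formula whose incidence graph is a forest and whose clauses have length at least three. Declare some variables *private*, meaning existentially quantified, and the rest *public*. The resulting relation on the public variables is tame. To see this, root each component at a variable, using $j$ as one of the roots. If a clause has a private child, use that child to satisfy it. Otherwise impose the disjunction of the literals at two of its children.

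**Budget sets.** An *intensity* is a measure $\nu$ on tame relations with
$$\|\nu\|=\sum_R\nu(R)(1+|R|)^5<\infty .$$
We identify a relation with its point mass and write $|\nu|$ for total mass. The instance $I_n(\nu)$ has $\mathrm{Poisson}(n\nu(R))$ random constraints of each type $R$. Its *violation* $V(\sigma)$ is the total arity of the constraints that $\sigma$ violates.

A *budget set* is
$$S=\{\sigma:V_0(\sigma)\le\rho_0n,\ V_1(\sigma)\le\rho_1n\}.$$
Here $V_0,V_1$ are the violations of instances $I_n(\nu_0),I_n(\nu_1)$, called classes 0 and 1, which are independent of each other and of the clock. We always assume $\|\nu_0+\nu_1\|\le\|2^kK\|$. The whole cube is a special case. By (2) and the Mecke formula,
$$\mathbb E\,c_S(K)=\mathbb P\big(S\ne\emptyset,\ H(S)<2^kn\big).\tag{3}$$

**Lemma 3.** *Let $S$ be a budget set and let $q\in[1,2]$. Let $Q$ be a deterministic set of assignments depending on at most $w$ variables. The following hold with $C=C(k)$.*

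*(a) If the literal $\ell$ avoids those variables, then $\mathbb E\,c_{S\cap Q}(\ell)^q\le C(1+w^2n^{q-2})$.*

*(b) If $R$ is tame, then $\mathbb E\,c_{S\cap Q}(R)^q\le C|R|^2\big(1+(w+|R|)^2n^{q-2}\big)$.*

*(c) The variables $c_S(K)^2$ are uniformly integrable over all $n$ and all budget sets. For fixed tame $R$, so are the variables $c_S(R)^2\mathbf 1\{R\text{ is placed on distinct variables}\}$.*

*Proof.* We enlarge the class of systems. Fix a set $W$ containing the variables on which $Q$ depends, and a subset $D\subset W$. Erase every constraint of classes 0 and 1, and every clock clause, that meets $D$. Call a literal *free* if its variable is outside $W$.

Over all such systems with $|W|\le w$, let $m_1(w)$ be the supremum of the $q$th moment of the cost of a free literal. Let $m_2(w)$ be the same supremum for a random 2-clause. Both are at most $(2^kn)^q$. Within this proof, $H,c,S_t$ refer to $S\cap Q$.

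*Two choices.* Let $\zeta$ be the first time at which $S_t$ is empty or at least $2\varepsilon n$ free literals are false throughout $S_t$. Any later clause made of these literals empties $S_t$. Hence $H-\zeta$ is stochastically at most $\varepsilon^{-k}E$, where $E$ is a standard exponential variable.

Let $x(u)$ be the number of free literals of cost greater than $u$, divided by $2n$. Then $x(u)\le\varepsilon$ for $u\ge H-\zeta$. Take random literals $\ell,\ell'$ and a continuous nondecreasing $\psi$ with $\psi(0)=0$. We obtain
$$\begin{aligned}\mathbb E[\psi(c(\ell\vee\ell'));\ \ell,\ell'\text{ free}]&=\mathbb E\int x(u)^2\,d\psi(u)\\&\le\varepsilon\,\mathbb E[\psi(c(\ell));\ \ell\text{ free}]+\mathbb E\psi(\varepsilon^{-k}E).\end{aligned}\tag{4}$$
Including the cases where a literal is not free gives
$$m_2(w)\le(\varepsilon+2w/n)\,m_1(w)+C_\varepsilon+(w/n)^2(2^kn)^q.$$
Put $h(w)=1+w^2n^{q-2}$. Since $2w/n\le\varepsilon+w^2/(\varepsilon n^2)$, it follows that
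$$m_2(w)\le2\varepsilon\, m_1(w)+C_\varepsilon h(w).\tag{5}$$

*Deleting a variable.* Let $\ell$ be free, with variable $v$. Form a new system by adding $v$ to $D$ and $W$, and imposing $\ell$ in $Q$. This does not decrease $H$.

The newly erased constraints, including clock clauses before time $2^kn$, are dominated by the following Poisson family. For each $R$ and each coordinate $j$, take $\mathrm{Poisson}\big((\nu_0+\nu_1+2^kK)(R)\big)$ constraints with a literal of $v$ in position $j$ and independent uniform literals elsewhere. This family is independent of the new system.

By tameness, the family is implied by $J$ independent random 2-clauses, where $\mathbb EJ^4\le C$. So $c(\ell)$ is at most the cost of these 2-clauses in the new system. Adding them one at a time gives
$$m_1(w)\le\sup\mathbb E\big[J^2m_2(w+2J)\big],$$
where the supremum is over the possible laws of $J$.

Let $m_*=\sup_w m_1(w)/h(w)$, which is finite. Since $h(w+2J)\le(2+8J^2)h(w)$, inequality (5) gives $m_*\le C(2\varepsilon m_*+C_\varepsilon)$. Taking $\varepsilon$ small proves (a), and also $m_2(w)\le Ch(w)$.

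A tame constraint is implied by at most $|R|/2$ independent random 2-clauses. This gives (b). For (c), apply (4) with $\psi(u)=(u^2-L)_+$ to each of these 2-clauses. Their literals are free when the variables are distinct. For $K$, one 2-clause suffices and $W=\emptyset$. Let $L\to\infty$ and then $\varepsilon\to0$. ∎

**Lemma 4.** *Let $\mu$ be a probability measure on relations of arity at most $r$, with $s\mu\le\nu_i$ for some $s>0$. Let $A$ be a fresh random constraint whose type has law $\mu$. Let $S^+$ be the budget set after $A$ is added to class $i$. Then*
$$0\le\mathbb E[H(S^+)-H(S\cap A)]\le C_r\sqrt{\rho_i/s}.$$
*If $\mu=K$, the bound can be replaced by $\omega(\rho_i/s)$. Here $\omega$ is a nondecreasing function depending only on $k$, with $\omega(x)\le C\sqrt x$ and $\omega(x)=o(\sqrt x)$ as $x\to0$.*

*Proof.* We have $S\cap A\subset S^+\subset S$. So the difference is at most $c_S(A)$. It vanishes unless the lexicographically first maximizer of $\tau$ on $S^+$ violates $A$.

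A maximizer violates at most $\rho_in$ constraints of class $i$. By the Mecke formula, the last event therefore has probability at most $\rho_i/s$. Now use Cauchy–Schwarz and Lemma 3(b),(c). ∎

Combining Lemma 4 with (1), (3) and the derivative formula gives, for $s=\nu_0(K)$,
$$-\frac1n\,\frac{\partial}{\partial s}\mathbb EH(S)\ \ge\ \mathbb P(S\neq\emptyset)-(2/e)^n-\omega(\rho_0/s).\tag{6}$$

## 3. Perturbing the threshold

Put
$$u_n(\nu)=\frac1n\,\mathbb E\min_\sigma V(\sigma)\ \text{ for }I_n(\nu),\qquad u(\nu)=\liminf_n u_n(\nu).$$
By the Poincaré inequality, $\min V$ has variance $O(n)$.

We use the following interpolation. Partition the variables into blocks of sizes $n_i$ and fix any constraints. *Adding $\mathrm{Poisson}(\beta n)$ global $k$-clauses gives no larger $\mathbb E\min V$ than adding $\mathrm{Poisson}(\beta n_i)$ clauses inside each block.*

Indeed, let $x_h$ be the fraction of literals whose imposition raises $\min V$ by at least $h$. A global clause raises $\min V$ by $\sum_{h=1}^kx_h^k$ on average. The same formula holds within each block. Convexity of $x^k$ and the derivative formula prove the claim. In particular, $nu_n(\beta K)$ is subadditive, so $u_n(\beta K)$ converges.

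Let $\alpha=\sup\{\beta\le2^k:u(\beta K)=0\}$. It is positive, because for small $\beta$ all but $o(n)$ clauses lie in tree components.

**Lemma 5.** *We have $\alpha<2^k$, and $H/n\to\alpha$ in probability. Moreover, $u((\alpha+x)K)/x^2\to\infty$ as $x\downarrow0$.*

*Proof.* Suppose that $u(\beta K)<\rho$. Integrate (6) over $s\in[0,\beta]$, with $\nu_0=sK$, $\nu_1=0$ and $\rho_0=\rho$. The budget sets are nonempty w.h.p., so
$$\liminf_n\frac{\mathbb EH}n\ge\beta-e(\rho),\qquad e(\rho)=\int_0^{2^k}\omega(\rho/s)\,ds .$$
Dominated convergence gives $e(\rho)=o(\sqrt\rho)$.

Thus $\liminf\mathbb EH/n\ge\alpha$, and (1) gives $\alpha\le2^k\log2$. For $\beta>\alpha$, concentration shows that $I_n(\beta K)$ is unsatisfiable w.h.p. Since $H/n$ is bounded, it follows that $H/n\to\alpha$.

Finally, for fixed $C$, the inequality $u((\alpha+x)K)<Cx^2$ would imply $x\le e(Cx^2)$. This fails for small $x$. ∎

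The next lemma removes one budget at the price of some $k$-clauses.

**Lemma 6.** *Let $\nu_1$ be supported on arities at most $r$. Suppose that the budget set is nonempty w.h.p. along a subsequence. There is a constant $C_r'$ such that, if $\omega(2\rho_0/\alpha)\le1/4$ and*
$$C_r'\sqrt{\rho_1|\nu_1|}<\delta\le\nu_0(K)-\alpha/2,$$
*then $u(\nu_0+\nu_1-\delta K)\le\rho_0$.*

*Proof.* First remove $\delta K$ from class 0. By (6), we then have $\mathbb EH(S)\ge\delta n/2$ for large $n$ in the subsequence.

Next give the two classes the intensities $\nu_0-\delta K+(1-\theta)\nu_1$ and $\theta\nu_1$, and decrease $\theta$ from 1 to 0. Adding a constraint $A$ to class 0 leaves a budget set containing $S\cap A$. Lemma 4 therefore bounds the total decrease of $\mathbb EH(S)$ by
$$n|\nu_1|\int_0^1C_r\sqrt{\rho_1/(\theta|\nu_1|)}\,d\theta\le\delta n/4,$$
if $C_r'=8C_r$.

At $\theta=0$, the budget set is thus nonempty with probability at least $\delta2^{-k-2}$. Concentration of $\min V$ finishes the proof. ∎

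A *direction* is a signed measure $v$ that becomes an intensity after a multiple of $K$ is added. Call it *feasible* if
$$u(\alpha K+\eta v)=O(\eta^2)\qquad(\eta\downarrow0).$$

**Lemma 7.** *(a) For $x>0$, the direction $xK$ is not feasible.*

*(b) Suppose that $R$ is implied by the conjunction of $R_1,\dots,R_h$ on disjoint sets of coordinates. Then, for $x\geq 0$,*
$$u(\nu+xR)\le(1+|R|)\,u\big(\nu+x(R_1+\dots+R_h)\big).$$

*(c) Positive multiples and sums of feasible directions are feasible.*

*Proof.* Part (a) is Lemma 5. For (b), group the constraints of types $R_1,\dots,R_h$ into constraints of type $R$. Fill unused coordinates with random literals. The Poisson counts match up to $O(\sqrt n)$.

For (c), multiples are immediate. Let $v,v'$ be feasible. Choose $L$ such that $\nu=v+LK$ and $\nu'=v'+LK$ are nonnegative, and put $\beta=\alpha-L\eta$. Choose sizes $n,n'\ge1/\eta$ for which $u_n(\beta K+\eta\nu)$ and $u_{n'}(\beta K+\eta\nu')$ are $O(\eta^2)$. These sizes can be taken arbitrarily large.

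Take the disjoint union of $n'$ copies of the first instance and $n$ copies of the second. It has $m=2nn'$ variables. By interpolation, making its $\beta K$ part global does not increase $\mathbb E\min V$.

Now give the other constraints a second, global, random placement. Discard any of them that, in either placement, repeats a variable or shares one with another of them. The expected total arity discarded is $O(\eta^2m)$. The two placements of the rest differ by a permutation and negation of variables, which preserves the law of the global clauses. Hence
$$u_m\big(\alpha K+\eta(v+v')/2\big)=O(\eta^2).\qquad∎$$

Part (c) allows $v$ and $v'$ to be witnessed by different subsequences. This is how we will obtain convergence along all $n$.

## 4. Gadgets inside the random formula

A *gadget* is a forest of $k$-clauses in which every clause contains a private variable and every public variable occurs exactly once. Isolated private variables are allowed. We identify formulas up to renaming and negating variables, and use the same letter for a gadget and its relation.

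An *exploration* of a formula has $p$ steps. Each step *opens* a variable, revealing all clauses that contain it. The variable is chosen by a fair coin:

- on heads, it is a new uniform variable, called a *root*;
- on tails, it is uniform among the variables seen but not yet opened, or a new root if there are none.

The exploration *fails* if a new root, or any other position in a newly revealed clause, repeats a variable already seen. Otherwise its *outcome* is a gadget whose private variables are the opened ones.

In $I_n(\alpha K)$, the outcome converges in law to that of the branching process in which each step reveals $\mathrm{Poisson}(k\alpha)$ new clauses. Call this law $\pi_p$. It has all size moments and gives positive mass to every gadget with $p$ private variables.

Two independent explorations of the same formula have asymptotically independent outcomes. Therefore
$$\mathbb P(\text{outcome}=Q\mid\text{formula})\to\pi_p(Q)\quad\text{in probability}.\tag{7}$$
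Define the direction $\xi_p=\pi_p-\alpha p(k-1)K$.

**Lemma 8.** *Fix $p$ and $x\ge0$. For small $\eta$, let $N=(\eta+O(\eta^2))n$ and $m=n-pN$. Run $N$ independent explorations of $G=I_n((\alpha+x\eta)K)$. One can couple these with*
$$I=I_m\big(\alpha K+\eta(\xi_p+xK)\big)$$
*so that the following holds after discarding clauses, constraints and explorations of expected total size $O(\eta^2n)+o(n)$. Up to renaming and negating variables, $G$ is obtained from $I$ by writing out each gadget constraint with its own private variables. These gadgets are the outcomes of the explorations.*

*Proof.* Call an exploration *bad* if it fails or sees a variable seen by another exploration. Sample $p$ candidate roots for each exploration in advance. Two explorations can meet only if a candidate root of one is within distance $2p$ of a candidate root of the other.

Balls of fixed radius have bounded size moments, by comparison with a branching process. So the expected number and total size of bad explorations are $O(N^2/n)+o(n)$. Discard them and the clauses they reveal.

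W.h.p. we can choose a pool of exactly $m$ unopened variables that contains the public variables of all good explorations. At most $p$ unopened variables per bad exploration lie outside the pool. Discard their clauses too.

Given everything revealed, the clauses on the pool form a Poisson formula of density
$$(\alpha+x\eta)(m/n)^{k-1}=\alpha+x\eta-\alpha p(k-1)\eta+O(\eta^2).$$
Changing $\alpha$ by $O(\eta)$ changes $\pi_p$ by $O(\eta)$ in total variation weighted by size. By (7), the numbers of outcomes of each type therefore agree with independent $\mathrm{Poisson}(\eta m\pi_p(Q))$ counts, up to the stated error.

Sample the gadget constraints of $I$ independently, and discard those that repeat or share variables. Match as many of the rest as possible to good explorations of the same type. A permutation and negation of the pool aligns the matched constraints. It preserves the conditional law of the pool clauses. Finally, adjust their density by $O(\eta^2)$. ∎

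A violated gadget $R$ has at most $p+|R|\le(p+1)|R|$ clauses. So Lemma 8 shows that, if $\xi_p+xK$ is feasible with $x>0$, then $xK$ is feasible. By Lemma 7,
$$y\,\xi_p+xK\ \text{ is not feasible for any }x,y>0.\tag{8}$$

**Test sequences.** Let $t_n/n\to\alpha$ and put $\lambda=t_n/(2n)^k$. Let $N_C$ count the arrivals of the clause $C$ before time $t_n$. For a nonempty forest $\Gamma$ of $k$-clauses with $\kappa$ components, put
$$Z_\Gamma=n^{-\kappa/2}\sum_{\text{copies }\Gamma'\text{ of }\Gamma}\ \prod_{C\in\Gamma'}(N_C-\lambda).$$
The summands are orthogonal. The number of copies, multiplied by $\lambda^{|\Gamma|}$, has order $n^\kappa$, where $|\Gamma|$ counts clauses. Hence $\mathbb EZ_\Gamma=0$ and $\mathbb EZ_\Gamma^2=O(1)$.

For a nonempty forest $T$, let $D_T=\prod_{C\in T}D_C$. Orthogonality and double counting of the copies containing $T$ give
$$\mathbb E(D_TZ_\Gamma)^2=O\Big(\frac{1}{\lambda^{|T|}\,\#\{\text{copies of }T\}}\Big)=O(1/n).\tag{9}$$
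Thus adding a fixed forest changes $Z_\Gamma$ by $o(1)$ in $L^2$.

Let $E_n$ be the event that no clause before time $2^kn$ repeats a variable. Its probability is bounded below. A *test sequence* is either $P_n=\mathbf 1_{E_n}$, or $P_n=\psi(Z_\Gamma)$ for some $t_n$, some $\Gamma$ and some Lipschitz $\psi$ with $|\psi|\le1$.

**Lemma 9.** *Explore the clock clauses that arrive before $\alpha n$, and condition on a fixed outcome $Q$. Let $\Pi^-$ be the clock restricted to the unopened variables.*

*(a) The conditioning changes the law of $\Pi$ by $o(1)$ in total variation.*

*(b) Up to a time change by a factor $1+O(1/n)$, the process $\Pi^-$ is a clock on $n-p$ variables. The public literals of $Q$ are independent of it, and within $o(1)$ in total variation of independent uniform literals.*

*(c) Let $A$ be a random set with $c(A)$ tight. W.h.p., every maximizer of $\tau$ on $A$ satisfies the revealed clauses, and $H(A)=H^-(A^-)$. Here $H^-$ is computed from $\Pi^-$, and $A^-$ consists of the restrictions of the members of $A$ that satisfy the revealed clauses.*

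*(d) For every test sequence, $P_n(\Pi)-P^-(\Pi^-)\to0$ in probability. Here $P^-$ is the corresponding test sequence on $n-p$ variables, with the same $\lambda$.*

*Parts (b)–(d) also hold for the exploration that opens only roots.*

*Proof.* Part (a) is (7). Part (b) follows from Poisson independence and symmetry.

For (c), choose $\delta_n\to0$ so slowly that $|H(A)-\alpha n|<\delta_nn$ w.h.p. W.h.p., no clause meeting an opened variable arrives within $\delta_nn$ of time $\alpha n$. Throughout that interval, the clock formula consists of the revealed clauses and those of $\Pi^-$. This proves (c).

Part (d) is immediate for $\mathbf 1_{E_n}$. For $Z_\Gamma$, symmetry lets us take the opened variables to be the last $p$. In the unconditioned Poisson formula, removing the summands that meet these variables changes $Z_\Gamma$ by $o(1)$ in $L^2$. By (9), so does adding a copy of $Q$.

Both facts survive conditioning on the event that no clause meets the last $p$ variables, since its probability is bounded below. This proves (d), because w.h.p. the clauses at the opened variables before $t_n$ are exactly the revealed ones. ∎

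## 5. The switch argument

Fix a gadget $R_0$, possibly empty. Let $y$ be a literal of one of its private variables, or a new public variable. For $j\ge0$, let $A^j$ be the relation defined by
$$R_0\wedge(y\vee z_1\vee\dots\vee z_j),$$
where the $z_i$ are new public variables. It is tame for $j\ge2$. Let $A^\infty$ be the relation of $R_0$. Let $B$ be a clause of length $\max(3,k-1)$.

A clause of length $h(k-2)+2$ is equivalent to a chain of $h$ clauses of length $k$. Consecutive clauses in the chain share a private variable with opposite signs. Put
$$\mathcal J=\{h(k-2):h\ge2\}.$$
Thus $A^j$ is the relation of a gadget when $j-1\in\mathcal J$.

In this section fix $j\in\mathcal J$. For $a\ge1$ and $b\ge0$, consider two *options*:

1. $a$ independent constraints of type $A^j$;
2. the corresponding $a$ constraints of type $A^\infty$, on the same literals, together with $b$ independent constraints of type $B$.

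Let $X$ and $Y_b$ be their costs.

The disjunction of the two options is a gadget $Q_b$, which we call a *switch*. To build it, take a new private variable $v$. Add the literal $v$ to each of the $a$ clauses $y\vee z_1\vee\dots\vee z_j$, and add $\neg v$ to each copy of $B$. Then write the long clauses as chains.

**Proposition 10.** *There is a constant $C$, depending only on $k$ and $A^j$, with the following property. If $b'\le b$ and*
$$\limsup_n\mathbb P(Y_b<X)>\varepsilon,\qquad\limsup_n\mathbb P(X<Y_{b'})>\varepsilon,$$
*then $\varepsilon(b-b')\le C(a+b)^{3/4}$.*

*Proof.* Pad $Q_b$ and $Q_{b'}$ with isolated private variables so that each has $p$ private variables. Put $\gamma=\pi_p(Q_b)$, $\gamma'=\pi_p(Q_{b'})$ and $d=a+b$. Let $r\ge3$ bound the arities of $A^j$, $A^\infty$ and $B$. As measures, the options are
$$O_1=aA^j,\qquad O_2(b)=aA^\infty+bB.$$
We show that the first hypothesis makes the direction
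$$\gamma^{-1}\xi_p+\tfrac\varepsilon4\big(O_2(b)-Q_b\big)-Cd^{3/4}K\tag{10}$$
feasible. Below, $\eta$ is small in terms of $a,b,\varepsilon$, and $n\to\infty$ with $n-p$ in the subsequence given by the hypothesis.

*Step 1: many switches take option 2.* Let $\sigma^*$ maximize $\tau$. By Lemma 9(b),(c), with probability at least $\gamma\varepsilon-o(1)$, an exploration has outcome $Q_b$ and $\sigma^*$ satisfies its option 2.

Run $\lfloor\eta n\rfloor$ explorations. By (7), the fraction with outcome $Q_b$ tends to $\gamma$. So, with probability at least $\varepsilon/2-o(1)$, the fraction with both properties is at least $\gamma\varepsilon/2$. Also, by Lemmas 5 and 9(c), the clauses before $\alpha n$ and the outcomes that $\sigma^*$ violates have expected total size $o(n)$.

Apply Lemma 8 with $x=0$. Adjust the number of switches in $I$ to $N'=\lfloor\gamma\eta m\rfloor$, which changes $O(\sqrt m)$ constraints. Markov's inequality gives a constant $D$, independent of $\eta$, such that the following event has probability at least $\varepsilon/4$:

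> Some assignment has violation at most $D\eta^2m$ in $I$ and satisfies option 2 in at least $\varepsilon N'/4$ switches.

*Step 2: the options can be chosen in advance.* Let $I_0$ be $I$ without its switches, and let $V_0$ be its violation. A *pattern* $e\in\{1,2\}^{N'}$ replaces each switch by the separate constraints of one option. Let $V_e$ be the violation of these constraints, and put
$$W_e=\min_\sigma\Big\{\frac{\gamma}{D\eta}V_0(\sigma)+V_e(\sigma)\Big\}.$$
On the event of Step 1, some pattern with at least $\varepsilon N'/4$ twos has $W_e\le3N'$.

Given $I_0$, the variable $W_e$ depends on at most $dN'$ independent constraints. Each affects it by at most $r$. McDiarmid's inequality and a union bound show that, outside an event of probability $2^{N'}\exp(-2N')$,
$$W_e\ge\mathbb E[W_e\mid I_0]-r\sqrt d\,N'\qquad\text{for all }e.$$

This conditional mean depends on $e$ only through its number $i$ of twos. It is $rd$-Lipschitz in $i$. For fixed $\eta$, the Poincaré and Efron–Stein inequalities give $\operatorname{Var}W_e=O(m)$. Using a finite grid of values of $i/N'$, we deduce that
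$$\max_e\big|\mathbb E[W_e\mid I_0]-\mathbb EW_e\big|=o(m)\quad\text{in probability}.$$

Consequently some *deterministic* pattern with $i\ge\varepsilon N'/4$ has $\mathbb EW_e\le2r\sqrt d\,N'+o(m)$. For this pattern, $W_e\le3r\sqrt d\,N'$ w.h.p.

*Step 3: removing the violations.* Pass to a subsequence on which $i/N'\to\theta\ge\varepsilon/4$. The constraints of the deterministic pattern are independent. Making their numbers Poisson changes only $o(m)$ of them. Hence the budget set with
$$\nu_0=\alpha K+\eta\xi_p-\gamma\eta Q_b,\qquad\nu_1=\gamma\eta\big((1-\theta)O_1+\theta O_2(b)\big),$$
$$\rho_0=3r\sqrt d\,D\eta^2,\qquad\rho_1=4r\sqrt d\,\gamma\eta$$
is nonempty w.h.p. The norm condition on budget sets holds for small $\eta$, since $\alpha<2^k$.

We have $|\nu_1|\le d\gamma\eta$. So Lemma 6 applies with $\delta=Cd^{3/4}\gamma\eta$, where $C$ depends only on $k$ and $r$. It gives $u(\nu_0+\nu_1-\delta K)=O(\eta^2)$.

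Each option implies $Q_b$. By Lemma 7(b), we can regroup all of $\nu_1$ into switches, except for $(\varepsilon/4)\gamma\eta\,O_2(b)$. The resulting bound is uniform in $\theta$. This proves that (10) is feasible.

*Step 4: exchanging the options.* In the same way, the second hypothesis makes
$$\gamma'^{-1}\xi_p+\tfrac\varepsilon4\big(O_1-Q_{b'}\big)-Cd^{3/4}K$$
feasible. Add this direction to (10), using Lemma 7(c).

Now regroup $O_1$ into $Q_b$, and regroup $O_2(b')$ into $Q_{b'}$. This leaves $b-b'$ copies of $B$, each of which implies a $k$-clause. Therefore
$$(\gamma^{-1}+\gamma'^{-1})\,\xi_p+\Big(\tfrac\varepsilon4(b-b')-2Cd^{3/4}\Big)K$$
is feasible. By (8), the coefficient of $K$ is not positive. ∎

## 6. Costs are asymptotically deterministic

For $L^1$-bounded sequences of random variables, define the seminorm
$$\|X\|_*=\sup_{\text{test sequences }P}\ \limsup_n|\mathbb E[X_nP_n]|.$$
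It is at most $\limsup_n\mathbb E|X_n|$. Write $X\approx Y$ if $\|X-Y\|_*=0$. If $X\approx g$ for a constant $g$, then $\mathbb EX_n\to g$, and $X_n$ is asymptotically uncorrelated with every test sequence.

**Proposition 11.** *Let $R$ be a gadget, a clause of length at least three, or a forest of $k$-clauses with all variables public. Then $c(R)\approx g(R)$ for a constant $g(R)$, and $g(K)=1$.*

*Proof.* All costs below are bounded in $L^2$, by Lemma 3. We may therefore ignore events of probability $o(1)$.

*Step 1: $c(K)\approx1$.* With $S$ the whole cube, the Mecke formula gives
$$\mathbb E[P_n;\,H<2^kn]=\mathbb E\int_0^H\mathbf 1\{S_t\cap K=\emptyset\}\,P_n(\Pi+(K,t))\,dt .$$
By (9), adding $K$ changes $P_n$ by $o(1)$ in probability, uniformly in $t$. So (1) and (2) give $\mathbb EP_n=\mathbb E[c(K)P_n]+o(1)$.

*Step 2: changing the length of a clause.* For a fixed tame $Q$, put $\Delta_Q(j)=c_Q(A^j)-c_Q(A^\infty)$. Omit $Q$ when it is the trivial relation. With $c'=c_{Q\cap A^\infty}$, we have
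$$\Delta_Q(j)=\min\{c'(A^0),c'(z_1),\dots,c'(z_j)\}.$$
Let $x(u)$ be the fraction of literals $z$ with $c'(z)>u$. The average of $\Delta_Q(j)$ over the $z_i$ is $\int_0^{c'(A^0)}x(u)^j\,du$. Lemma 3(a) gives $\mathbb E\int_0^\infty x(u)\,du=O(1)$, since literals that are not free have probability $O(1/n)$ and cost $O(n)$.

Fix $j\ge2$ and an infinite arithmetic progression of integers $i\ge2$. By the Weierstrass theorem, the powers $x^{i-1}$ span a dense subspace of the continuous functions on $[0,1]$ that vanish at 0. So for each $\varepsilon>0$ there is a finite sum with $|x^j-\sum_i\beta_ix^i|\le\varepsilon x$ on $[0,1]$.

It follows that $\Delta_Q(j)$ is a $\|\cdot\|_*$-limit of linear combinations of the $\Delta_Q(i)$, with $i$ in the progression. The coefficients do not depend on $Q$.

*Step 3: additivity.* We claim that
$$c_Q(R)\approx c(R)\tag{11}$$
whenever $Q$ is tame, and $R$ is a gadget or some $A^j$ with $j\ge2$.

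First let $Q$ be a gadget with $p$ private variables, and let $R$ be any tame relation. Explore a clock on $n+p$ variables and condition on the outcome $Q$. Lemma 9 gives
$$\mathbb E[c_Q(R)P_n]=\mathbb E[c^+(R)P^+]+o(1),$$
where $+$ refers to the unconditioned system on $n+p$ variables. The right side depends on $Q$ only through $p$. Comparing with the gadget made of $p$ isolated variables proves (11) in this case.

The identity $c_Q(R)-c(R)=c_R(Q)-c(Q)$ now gives (11) when $R$ is a gadget and $Q$ is tame. Step 2, with the progression $1+\mathcal J$, extends this to $R=A^j$.

*Step 4: applying the switch argument.* Let $\mathcal L$ be the space of sequences that are $\approx$ a constant multiple of $c(B)$. It is closed under $\|\cdot\|_*$, because it is at most one-dimensional modulo null sequences. We show that $\Delta(j)\in\mathcal L$ for $j\in\mathcal J$.

By (11),
$$X\approx a\,c(A^j),\qquad Y_b\approx a\,c(A^\infty)+b\,c(B).$$
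Couple the $Y_b$ so that they increase with $b$. Lemma 3(b), with $q=3/2$, bounds each successive cost. So, in the limit superior as $n\to\infty$,
$$\|X\|_{3/2}\le Ca,\qquad\|Y_b\|_{3/2}\le C(a+b),\qquad\mathbb E|Y_b-Y_{b'}|\le C|b-b'|,$$
with $C$ independent of $a,b,b'$.

Fix $L>2+\sup_n\mathbb E\,c(A^j)$. Take $\varepsilon$ small, and then $a$ large. Let $b\le La$ be the largest integer with $\limsup_n\mathbb P(Y_b<X)>\varepsilon$, or let $b=0$ if there is none. Put $b'=\max(0,b-\lceil\varepsilon a\rceil)$.

Then $\limsup_n\mathbb P(X<Y_{b'})\le\varepsilon$. If $b'=0$, this holds because $X\ge Y_0$. Otherwise it follows from Proposition 10, since $\varepsilon^2a>C((1+L)a)^{3/4}$ for large $a$. Hölder's inequality now gives
$$\limsup_n\mathbb E(Y_{b'}-X)_+\le C\varepsilon^{1/3}a.$$

Since $\mathbb E\,c(B)\ge\mathbb E\,c(K)\to1$, it follows that $b'\le(L-2+C\varepsilon^{1/3})a$. Thus $b+1\le La$. By the maximality of $b$, we have $\limsup_n\mathbb P(Y_{b+1}<X)\le\varepsilon$. Finally,
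$$|X-Y_{b'}|\le(Y_{b'}-X)_++(X-Y_{b+1})_++(Y_{b+1}-Y_{b'}).$$
Take expectations and divide by $a$. We obtain
$$\big\|\Delta(j)-(b'/a)\,c(B)\big\|_*\le C\varepsilon^{1/3}.$$
Hence $\Delta(j)\in\mathcal L$ for $j\in\mathcal J$. By Step 2, this holds for all $j\ge2$.

*Step 5: clauses and gadgets.* Taking $R_0$ empty shows that $\mathcal L$ contains the cost of every clause of length at least three. Since $c(K)\approx1$, the space $\mathcal L$ consists exactly of the sequences that are $\approx$ a constant.

For gadgets, use induction on the number of clauses. Some clause has at least $k-1$ variables that occur nowhere else. If one of these is private, the clause can be deleted without changing the constraint. Otherwise the gadget is $A^{k-1}$ for a smaller gadget $R_0$. Its cost is then $c(R_0)+\Delta(k-1)\in\mathcal L$.

*Step 6: forests.* Let $T$ be a forest with $p$ variables, all public. Place it at random, and explore by opening exactly its variables. Given a labelled outcome $\Sigma$, both $\Sigma$ and $\Sigma\cup T$ are gadgets in which the opened variables are private. By Lemma 9(c), w.h.p.
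$$c(T)=c^-(\Sigma\cup T)-c^-(\Sigma).$$
Apply Step 5 and Lemma 9(b),(d), and average over $\Sigma$. The law of $\Sigma$ converges and $c(T)$ is bounded in $L^2$. Hence $c(T)\approx\mathbb E[g(\Sigma\cup T)-g(\Sigma)]$, with the expectation taken under the limit law. ∎

## 7. Proof of Theorem 1

**Removing the arrival times.** Choose $t_n$ such that $t_n/n\to\alpha$ and $H-t_n\to\infty$ in probability. Let $G=(N_C)$ be the formula at time $t_n$, and put
$$F(G)=\mathbb E[\max(H,t_n)\mid G].$$
Adding a clause $C$ at time $t$ changes $H$ by at most $c(C)\mathbf 1\{t<H\}$. The Poincaré inequality and Lemma 3(c) give
$$\operatorname{Var}\min(H,t_n)\le t_n\,\mathbb E[c(K)^2;\ H-c(K)<t_n]=o(n),$$
$$\mathbb E\operatorname{Var}(\max(H,t_n)\mid G)\le\mathbb E[c(K)^2(H-t_n)_+]=o(n).$$
Hence $\operatorname{Var}(H-F)=o(n)$.

**The expansion.** For a multiset $\Gamma$ of clauses, put $a_n(\Gamma)=\mathbb ED_\Gamma F$. This depends only on the type of $\Gamma$ up to renaming and negating variables. The chaos expansion splits $F-\mathbb EF$ into orthogonal components indexed by types. Their variances are
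$$U_n(\Gamma)=\#\{\text{copies of }\Gamma\}\,\frac{\lambda^{|\Gamma|}}{\Gamma!}\,a_n(\Gamma)^2\ \asymp\ n^{v(\Gamma)-(k-1)|\Gamma|}\,a_n(\Gamma)^2 .\tag{12}$$
Here $v(\Gamma)$ counts variables, and $\Gamma!$ is the product of the factorials of the multiplicities. Since $|D_CF|\le\mathbb E[c(C)\mid G]$, we have
$$\sum_\Gamma|\Gamma|\,U_n(\Gamma)=\lambda\sum_C\mathbb E(D_CF)^2=O(n).\tag{13}$$
So types with more than $d$ clauses contribute $O(n/d)$ in total. We now show that $U_n(\Gamma)=o(n)$ for every fixed type that is not a tree.

**Types with a cycle.** Suppose that some component $\Delta$ of $\Gamma$ is not a tree. This includes repeated variables and repeated clauses. Then $v(\Delta)\le(k-1)|\Delta|$.

In each copy of $\Gamma$, select such a component and a clause $C$ in it. Write $D_CF=\phi_C+\phi_C'$, where $\phi_C$ is $D_CF$ truncated to $[-L,L]$.

Apply Parseval's identity to $\phi_C'$. Apply it also to $D_{\Delta-C}\phi_C$, which is bounded by $2^{|\Delta|}L$, to sum over the other components of $\Gamma$. This gives
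$$U_n(\Gamma)\le C_\Gamma\Big(\lambda\sum_C\mathbb E\phi_C'^2+L^2n^{v(\Delta)-(k-1)|\Delta|}\Big)\le C_\Gamma\Big(t_n\,\mathbb E(c(K)-L)_+^2+L^2\Big).$$
Let $n\to\infty$ and then $L\to\infty$. Lemma 3(c) gives $U_n(\Gamma)=o(n)$.

**Disconnected forests.** For a tree $T$, let $\varphi_T(G)$ be the average of $D_{T'}F$ over the copies $T'$ of $T$. By Lemma 3(c), the variables $\varphi_T^2$ are uniformly integrable.

For a fixed forest $T'$, the difference $F(G)-F(G+T')$ equals $\mathbb E[c(T')\mid G]+o(1)$ in $L^1$. Proposition 11 therefore gives, for every bounded Lipschitz $\psi$ and every forest $\Gamma'$,
$$\mathbb E[\varphi_T\,\psi(Z_{\Gamma'})]=a(T)\,\mathbb E\psi(Z_{\Gamma'})+o(1),\qquad a(T)=-\sum_{T'\subset T}(-1)^{|T\setminus T'|}g(T').$$
Taking $\psi=1$ shows that $a_n(T)\to a(T)$.

Next take $\psi$ to be truncation to $[-L,L]$. Then $|\mathbb E\psi(Z_{\Gamma'})|=O(1/L)$. The truncation error on the left is at most $\|Z_{\Gamma'}\|_2\,\|\varphi_T\mathbf 1\{|Z_{\Gamma'}|>L\}\|_2$, which tends to zero as $L\to\infty$, uniformly in $n$. Hence
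$$\mathbb E[\varphi_TZ_{\Gamma'}]\to0 .$$

Let $\Gamma$ be the disjoint union of $T$ and a forest $\Gamma'$ with $\kappa\ge1$ components. Poisson integration by parts gives $\mathbb E[f\prod_{C\in\Gamma'}(N_C-\lambda)]=\lambda^{|\Gamma'|}\mathbb ED_{\Gamma'}f$. So the last limit says that
$$n^{\kappa/2}\,\operatorname{avg}\,a_n(T'+\Gamma'')\to0,$$
where the average is over all pairs of copies $T'$ of $T$ and $\Gamma''$ of $\Gamma'$.

Consider overlapping pairs whose sum has a given type $\Delta$, and put $h=v(\Gamma)-v(\Delta)\ge1$. They form a fraction $O(n^{-h})$ of all pairs. By (12) and (13), $|a_n(\Delta)|=O(n^{(h-\kappa)/2})$. Their contribution to the last display is therefore $O(n^{-h/2})$.

Thus $n^{\kappa/2}a_n(\Gamma)\to0$, and $U_n(\Gamma)\asymp n^{\kappa+1}a_n(\Gamma)^2=o(n)$.

**Trees.** The component of a tree $T$ is $\sqrt n\,a_n(T)Z_T$. We have proved that
$$\lim_{d\to\infty}\limsup_n\Big\|\frac{H-\mathbb EH}{\sqrt n}-\sum_{\text{trees }|T|\le d}a(T)Z_T\Big\|_2=0 .$$
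The $Z_T$ are orthogonal. Their variances tend to $2(\alpha/2)^{|T|}/\operatorname{aut}(T)$, where $\operatorname{aut}(T)$ counts the signed permutations of the variables of $T$ that preserve it.

Consider a joint cumulant of order $r\ge3$ of the $Z_T$. Only tuples of copies that are connected through shared clauses contribute. If their union has $e$ clauses, there are $O(n^{1+(k-1)e})$ such tuples, and each contributes $O(n^{-r/2}\lambda^e)$. The cumulant is therefore $O(n^{1-r/2})$, and the $Z_T$ converge jointly to independent Gaussians.

The one-clause tree has $a(T)=-1$ and contributes $\alpha$ to the variance. So $(H-\mathbb EH)/\sqrt n$ converges, together with its variance, to $N(0,\alpha+s_k^2)$, where
$$s_k^2=\sum_{\text{trees }|T|\ge2}\frac{2(\alpha/2)^{|T|}}{\operatorname{aut}(T)}\,a(T)^2 .\tag{14}$$
The sum is finite by (13).

**Return to $M_n$.** Clock clauses with distinct variables arrive at rate $\theta_n=1-O(1/n)$. Use them to define $M_n$, and let $H^\circ$ be the arrival time of the $M_n$th one.

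Both $H^\circ$ and the $Z_T$ are independent of $E_n$. On $E_n$ we have $H=\min(H^\circ,2^kn)$. Since $\mathbb P(E_n)$ is bounded below, the $L^2$ approximation by trees also holds for $\min(H^\circ,2^kn)$. The union bound behind (1) removes the truncation. Thus $H^\circ$ has the same limit law and limiting variance as $H$.

Given $M_n$, the variable $\Theta=\theta_nH^\circ$ is a sum of $M_n$ independent standard exponentials. Hence
$$\mathbb EM_n=\mathbb E\Theta=\alpha n+o(n),\qquad\operatorname{Var}M_n=\operatorname{Var}\Theta-\mathbb EM_n=s_k^2n+o(n).$$
In particular $M_n/n\to\alpha$. Conditioning on $M_n$ gives
$$\mathbb E\,e^{it(\Theta-\mathbb E\Theta)/\sqrt n}=e^{-\alpha t^2/2}\,\mathbb E\,e^{it(M_n-\mathbb EM_n)/\sqrt n}+o(1),$$
which proves the central limit theorem.

Wilson [20] proved that, for fixed $1>p_1>p_2>0$, it takes $\Omega(\sqrt n)$ clauses for the satisfiability probability to fall from $p_1$ to $p_2$. With Chebyshev's inequality, this gives $s_k>0$. Convergence of the distribution functions is uniform because the limit is continuous. ∎

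## 8. Proof of Theorem 2

Let $S$ be the whole cube. For $t<H$, let $y_t$ be the fraction of literals that are false throughout $S_t$, and put $y=y_{H-}$. On $E_n\cap\{H<2^kn\}$ we have $f_n=2y$. Also, $f_n$ is independent of $E_n$.

A random clause empties $S_t$ with probability $y_t^k$. The Mecke formula therefore gives
$$\mathbb E[y^j\mathbf 1_{E_n}]=\mathbb E\Big[\mathbf 1_{E_n}\int_0^Hy_t^{k+j}\,dt\Big]+o(1).$$
The error accounts for the cutoff and for an emptying clause that repeats a variable. It vanishes by (1) and Lemma 3.

By (2), the integral is the conditional mean cost of a random clause of length $k+j$. Apply Proposition 11 with the test sequence $\mathbf 1_{E_n}$. It shows that every moment of $f_n$ converges. Since $f_n\in[0,1]$, its law converges.

Finally, the Mecke formula and Lemma 3(a) give, for a random literal $\ell$,
$$\mathbb P(y\le\varepsilon,\ H<2^kn)=\mathbb E\int_0^Hy_t^k\mathbf 1\{y_t\le\varepsilon\}\,dt\le\varepsilon^{k-1}\,\mathbb E\,c(\ell)\le C\varepsilon^{k-1}.$$
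Dividing by $\mathbb P(E_n)$ gives the stated bound. ∎

## References

1. E. Abbe, A. Montanari. On the concentration of the number of solutions of random satisfiability formulas. *Random Structures Algorithms* 45 (2014).
2. A. Amraoui, A. Montanari, T. Richardson, R. Urbanke. Finite-length scaling for iteratively decoded LDPC ensembles. *IEEE Trans. Inform. Theory* 55 (2009).
3. M. Bayati, D. Gamarnik, P. Tetali. Combinatorial approach to the interpolation method and scaling limits in sparse random graphs. *Ann. Probab.* 41 (2013).
4. B. Bollobás, C. Borgs, J. Chayes, J. H. Kim, D. B. Wilson. The scaling window of the 2-SAT transition. *Random Structures Algorithms* 18 (2001).
5. G. Carenini. A polynomial scaling window for random $k$-SAT and a proof of the satisfiability conjecture. ECCC TR26-229 (2026).
6. A. Dembo, A. Montanari. Finite size scaling for the core of large random hypergraphs. *Ann. Appl. Probab.* 18 (2008).
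7. J. Ding, A. Sly, N. Sun. Proof of the satisfiability conjecture for large $k$. *Ann. of Math.* 196 (2022).
8. S. Franz, M. Leone. Replica bounds for optimization problems and diluted spin systems. *J. Stat. Phys.* 111 (2003).
9. E. Friedgut, with an appendix by J. Bourgain. Sharp thresholds of graph properties, and the $k$-SAT problem. *J. Amer. Math. Soc.* 12 (1999).
10. D. Gamarnik. The satisfiability conjecture for random $k$-SAT formulas. Human-friendly exposition of the recent OpenAI resolution. arXiv:2611.10139.
11. S. Janson. Orthogonal decompositions and functional limit theorems for random graph statistics. *Mem. Amer. Math. Soc.* 111 (1994).
12. S. Kirkpatrick, B. Selman. Critical behavior in the satisfiability of random Boolean expressions. *Science* 264 (1994).
13. G. Last, M. Penrose. *Lectures on the Poisson Process*. Cambridge University Press (2017), Chapters 4, 18, 19.
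14. R. Monasson, R. Zecchina, S. Kirkpatrick, B. Selman, L. Troyansky. Determining computational complexity from characteristic 'phase transitions'. *Nature* 400 (1999).
15. OpenAI. A limiting satisfiability threshold for every fixed clause size; Variance of the random $k$-SAT hitting time; Linear variance of the random 3-SAT hitting time; Computing the random 3-SAT threshold. Preprints (2026).
16. D. Panchenko. The satisfiability threshold for random $K$-SAT and the zero-temperature Mézard–Parisi formula. arXiv:2611.35973.
17. J. Salez. The interpolation method for random graphs with prescribed degrees. *Combin. Probab. Comput.* 25 (2016).
18. K. Szczegot. Sharp approximation for density dependent Markov chains. arXiv:0908.2088.
19. Turing Agent: agentic formal verification for mathematical research. arXiv:2611.21299, Appendix C.
20. D. B. Wilson. On the critical exponents of random $k$-SAT. *Random Structures Algorithms* 21 (2002).
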